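# Low-complexity expansions in every algebraic base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let β be any algebraic number with |β| > 1. Let (aₙ) be a sequence over a finite set of algebraic numbers that has linear factor complexity or is generated by a morphism of exponential growth. We prove that ∑aₙβ⁻ⁿ is transcendental unless its tails take finitely many values, in which case it lies in the field generated by β and the digits. This proves Cobham's conjecture on morphic numbers in all algebraic bases and removes the Pisot–Salem hypothesis from the Adamczewski–Bugeaud complexity theorem. It also answers a question of Seo and Steiner on Arnoux–Rauzy words and gives new results on ξ(p/q)ⁿ modulo 1. The proof combines the renormalization used for maps with a hole with the Subspace Theorem.

## 1. Introduction

Let $\mathbf a=a_0a_1\cdots$ be a word over a finite set $\mathcal A$ of algebraic numbers, and let $P_{\mathbf a}(n)$ count its factors of length $n$. The word has *zero entropy* if $\log P_{\mathbf a}(n)=o(n)$, and similarly for a set of words.

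We say that $\mathbf a$ is *morphic of exponential growth* if it is a letter-to-letter image of a fixed point $\varphi^\infty(b)$ of a morphism $\varphi$, where every letter occurs in the fixed point and the incidence matrix of $\varphi$ has spectral radius greater than 1.

Cobham's conjecture in algebraic bases (see [K+, §1]) asserts that for such a word and every algebraic $\beta$ with $|\beta|>1$,

$$\sum_{n\ge0}a_n\beta^{-n}\ \text{ is transcendental or lies in }\mathbb Q(\beta,\mathcal A).\tag{D}$$

The same question arises for words with $\liminf P_{\mathbf a}(n)/n<\infty$.

### Previous results

**Special bases.** Adamczewski and Bugeaud [AB1] proved (D) for words of linear complexity when $\beta$ is an integer, a Pisot number or a Salem number. Morphic words of exponential growth in integer bases were treated in [ACG]. In other bases this method needs repetitions that are long in terms of the Mahler measure of $\beta$ [AB2]. Nguyen [N] weakened this to approximate repetitions.

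**Special words.** In arbitrary algebraic bases, (D) was known in the following cases.

- Automatic words, by Mahler's method (Adamczewski and Faverjon [AF1]). The multivariate form of that method [AF2, Br] involves admissibility conditions on the matrix and the point.
- Sturmian words [LOW, BL].
- Fixed points of irreducible Pisot morphisms on two letters, and on larger alphabets assuming the Pisot conjecture (Kebis, Luca, Ouaknine, Scoones and Worrell [K+]).
- Certain $S$-adic words whose Rauzy fractals tile (Seo and Steiner [SS]). They ask whether every Arnoux–Rauzy word gives a transcendental number in every algebraic base [SS, Question 1.1].

**Powers of rationals.** Let $p>q\ge2$ be coprime, $m_0\ge1$ and $m_{n+1}=\lceil pm_n/q\rceil$. Dubickas [D1] proved $\liminf P_{\mathbf a}(n)/n\ge\log q/\log(p/q)$ for the word $a_n=qm_{n+1}-pm_n$. For $3/2$ this bound is $1.709\ldots$. Stephan [St1, St2] proved superlinear complexity for the analogous word attached to $(3/2)^n$, and obtained conditional results for the word above. Whether that word can be automatic is stated as open in [St2].

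Flatto, Lagarias and Pollington [FLP] showed that $\xi(p/q)^n \bmod 1$, with $\xi>0$, cannot stay in an interval shorter than $1/p$. Intervals of length exactly $1/p$ were excluded in almost every position by Bugeaud [Bu], and in every position when $p<q^2$ by Dubickas [D2].

### New results

Clark [Cl], extending Glendinning and Sidorov [GS], describes the orbits that avoid a hole by means of extremal pairs of words $(s,t)$ and their Farey descendants. One uses the pair as a new alphabet, forms a new pair by concatenations and powers, and repeats. The following definition keeps only this feature.

For a set $D$ of finite words, let $D^{(0)}$ be $D$ together with the empty word, and put
$$D^{(k+1)}=\{UV,\ U^e:\ U,V\in D^{(k)},\ e\ge0\}.$$

**Definition.** The word $\mathbf a$ is *renormalizable* if there are an integer $d$, integers $L_j\to\infty$, and sets $D_j$ of at most $d$ words of length at most $L_j$, with the following property. For every $M$ there is a $k$ such that, for all large $j$, the set $D_j^{(k)}$ contains a prefix of $\mathbf a$ of length at least $ML_j$.

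Let $\mathcal R$ be the class of renormalizable words of zero entropy.

**Theorem 1.** *Let $K$ be a number field, $v$ a place of $K$, and $\beta\in K$ with $|\beta|_v>1$. Let $\mathbf a\in\mathcal R$ have alphabet $\mathcal A\subset K$, and define its tails by*
$$x_n=\sum_{i\ge0}a_{n+i}\beta^{-i}\in K_v .$$
*Then $x_0$ is algebraic if and only if $\{x_n:n\ge0\}$ is finite. In that case $x_0\in\mathbb Q(\beta,\mathcal A)$.*

For infinite binary words $u=0\cdots$ and $u'=1\cdots$, let $X(u,u')$ be the survivor set of the hole $(u,u')$. It consists of the words with no suffix lexicographically strictly between $u$ and $u'$.

**Theorem 2.** *The class $\mathcal R$ contains:*

*(a) every word with $\liminf P_{\mathbf a}(n)/n<\infty$;*

*(b) every morphic word of exponential growth;*

*(c) every element of a survivor set $X(u,u')$ of zero entropy.*

*Hence (D) holds for all these words in every algebraic base.*

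The exact criterion in Theorem 1 often eliminates the algebraic alternative.

**Corollary 3.** *Let $\beta$ be algebraic with $|\beta|>1$.*

*(a) If $\beta>1$ is real, the greedy $\beta$-expansion of an algebraic number in $[0,1]$ is eventually periodic or lies outside $\mathcal R$. In the second case $P(n)/n\to\infty$.*

*(b) If $\mathbf a$ is a uniformly recurrent dendric word on at least two algebraic letters, then $\sum a_n\beta^{-n}$ is transcendental. This includes all Arnoux–Rauzy words.*

**Corollary 4.** *Let $\beta>1$ be real algebraic, and not an integer, Pisot number or Salem number. Let $\sum c_iX^i\in\mathbb Z[X]$ be its minimal polynomial. If $\xi\ne0$ is real and $m_n=\xi\beta^n+O(1)$ are integers, then the bounded sequence $a_n=\sum_i c_im_{n+i}$ is not in $\mathcal R$.*

In particular, the parity word of every positive orbit of $m\mapsto\lceil3m/2\rceil$ satisfies $P(n)/n\to\infty$ and is not automatic.

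For a compact interval $I$, let $\Omega(I)$ be the set of integer sequences of the form $(p\theta_n-q\theta_{n+1})_{n\ge0}$ with all $\theta_n\in I$.

**Theorem 5.** *Let $p>q\ge2$ be coprime. In each of the following cases there is no real $\xi\neq0$ with $\xi(p/q)^n\in I+\mathbb Z$ for all $n\ge0$:*

*(a) $|I|=1/p$;*

*(b) $|I|<1/q$, the interval $pI-qI$ contains at most two integers, and $\Omega(I)$ has zero entropy.*

The first two conditions in (b) hold whenever $|I|<2/(p+q)$.

These results are qualitative. They give no rate for $P(n)/n\to\infty$, and they do not settle Mahler's problem on $Z$-numbers.

### Method

Renormalization places the partial sums of the series in a finite-dimensional vector space over a field generated by powers of $\beta$. We show that on such a space all places with $|\beta|_w>1$ define equivalent norms (Proposition 10). An algebraic value at one of these places is therefore the value at all of them, and this bounds the tails.

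To prove Proposition 10 we multiply one small linear form by many monomials. This device comes from Corvaja and Zannier [CZ1] and from the theory of moving targets [RV]. Corvaja and Zannier [CZ2] also applied the Subspace Theorem to Mahler-type series.

## 2. Words of linear complexity and morphic words

Write $\mathbf a[i,i')=a_i\cdots a_{i'-1}$. An eventually periodic word $UV^\infty$ lies in $\mathcal R$: take $D_j=\{U,V\}$.

**Lemma 6.** *Suppose all words of $D$ have length at most $L$. If $W\in D^{(k)}$ and $0\le N\le|W|$, then $W$ has a prefix in $D^{(2k)}$ with length in $[N,N+L]$.*

*Proof.* Use induction on $k$. If $k=0$ or $W$ is empty, take $W$.

Let $W=UV$. If $N\le|U|$, apply the hypothesis to $U$. Otherwise apply it to $V$ and $N-|U|$, and prepend $U$.

Let $W=U^e$. Write $N=f|U|+N'$ with $0\le f<e$ and $0\le N'\le|U|$. Apply the hypothesis to $U$ and $N'$, and prepend $U^f$. Each case adds at most two levels. ∎

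**Lemma 7.** *Let $D_0,D_1,\ldots$ be sets of at most $d$ words, those of $D_i$ having length at most $N_i$. Suppose that $N_i/\gamma^i\to\infty$ for some $\gamma>1$. Suppose also that there is a $k_0$ such that, for all $i$, the set $D_i^{(k_0)}$ contains $D_{i+1}$ and a prefix of $\mathbf a$ of length at least $N_i$. Then $\mathbf a$ is renormalizable.*

*Proof.* A sequence tending to infinity has infinitely many terms that are at most all later terms. So infinitely many $i$ satisfy $N_{i+k}\ge\gamma^kN_i$ for all $k\geq0$. For these $i$, the set $D_i^{((k+1)k_0)}$ contains a prefix of length at least $\gamma^kN_i$. ∎

**Proof of Theorem 2(b).** Let $D_i$ consist of the coded images of the words $\varphi^i(c)$, where $c$ runs over the letters, and let $N_i$ be their greatest length. Then $N_i^{1/i}$ tends to the spectral radius, which exceeds 1.

Choose $r$ such that $\varphi^r(b)$ contains every letter. The prefix $\varphi^i(\varphi^r(b))$ has length at least $N_i$. Its coded image and the words of $D_{i+1}$ are concatenations of boundedly many words of $D_i$, so Lemma 7 applies. The entropy is zero because morphic words have complexity $O(n^2)$ [AS, §10.4]. ∎

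**Proof of Theorem 2(a).** The entropy is zero because $\log P$ is subadditive. We may assume that $\mathbf a$ is not eventually periodic.

Fix an integer $C$ with $P(n)\le Cn$ for infinitely many $n$. Averaging over $n/2\le m<n$ gives infinitely many $m$ with
$$P(m)\le2Cm,\qquad P(m+1)-P(m)\le3C.$$
Fix such an $m$. Call a factor of length $m$ *special* if it can be followed by two different letters. There are at most $3C$ special factors. Call a position special if a special factor starts there.

Any $P(m)+1$ consecutive positions include a special one. Otherwise some factor would recur with all intermediate continuations forced, and $\mathbf a$ would be eventually periodic.

Let $D$ consist of:

- the prefix before the first special position $i_0$;
- the words $\mathbf a[i,i')$, where $i<i'$ are consecutive special positions;
- for each special factor $u$, the prefix $r(u)$ whose length is the least period of $u$.

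A word of the second kind is determined by the special factor at $i$ and the letter following it. Thus $|D|\le1+3C|\mathcal A|+3C$. All words of $D$ have length at most $L=3Cm$.

Given a special position $i_l$ carrying the factor $u$, let $i_l'$ be the last position in $[i_l,i_l+m/2]$ where $u$ starts. Let $i_{l+1}$ be the first special position after $i_l'$.

If $i_l'>i_l$, then $i_l'-i_l\le m/2$ is a period of $u$. By the Fine–Wilf theorem it is a multiple of the least period. So $\mathbf a[i_l,i_l')$ is always a power of $r(u)$, and $\mathbf a[0,i_l)\in D^{(l+2)}$.

If $i_l<i_{l'}$ carry the same factor, then $i_{l'}>i_l+m/2$ by construction. Hence $i_{l+3C}>i_l+m/2$. For $l=18C^2M$ we get $i_l\ge ML$, and this $l$ does not depend on $m$. ∎

## 3. Renormalization at a hole

We need a form of the dichotomy behind [GS] and [Cl, §3]: either the passage to a new pair of words continues forever, or the hole is avoided by a set of positive entropy. We also need uniform control of the initial part discarded at each step, so we give a full proof.

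We use the elementary substitutions (compare [KSZ])
$$\mu_L:0\mapsto0,\ 1\mapsto10;\qquad \mu_R:0\mapsto01,\ 1\mapsto1;\qquad\mu_M:0\mapsto01,\ 1\mapsto10.$$
They are injective, and they preserve first letters and the lexicographic order. Exchanging 0 and 1 exchanges $\mu_L$ and $\mu_R$ and preserves $\mu_M$.

An infinite binary word $y$ is *dominated* by $z$ if one of the following holds:

- $y$ begins with 0, and $y\preceq z'$ for some suffix $z'$ of $z$ beginning with 0;
- $y$ begins with 1, and $y\succeq z'$ for some suffix $z'$ of $z$ beginning with 1.

Let $U\ne V$ be finite binary words that are rearrangements of each other. Let $Y(U,V)$ be the set of suffixes of words in $\{U,V\}^{\mathbb N}$. This set has positive entropy. Since $U$ contains both letters and can always be prepended,

$$\text{for each }y\in Y(U,V)\text{ there are }m,m'\ge0\text{ with }01^my,\ 10^{m'}y\in Y(U,V).\tag{1}$$

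Call $Y(U,V)$ a *horseshoe for $z$* if all its elements are dominated by $z$.

**Lemma 8.** *Suppose $z$ contains both letters and $Y(U,V)$ is a horseshoe for $z$. Then $Y(\mu U,\mu V)$ is a horseshoe for $\mu(z)$, for each $\mu\in\{\mu_L,\mu_R,\mu_M\}$.*

*Proof.* The words $\mu(y)$ with $y\in Y(U,V)$ are dominated by $\mu(z)$. It remains to treat suffixes that start inside the image of a letter.

For $\mu_L$, such a suffix is $0\mu_L(y)=\mu_L(0y)$ with $y\in Y(U,V)$. By (1), we have $0y\preceq01^my\preceq z'$ for some suffix $z'=0\cdots$ of $z$. Now apply $\mu_L$.

For $\mu_M$, we have $0\mu_M(y)\preceq0(10)^\infty=\mu_M(0^\infty)\preceq\mu_M(z')$ for any suffix $z'=0\cdots$ of $z$. The remaining cases are symmetric. ∎

**Proposition 9.** *A binary word with no horseshoe is renormalizable.*

*Proof.* Let $z$ have no horseshoe. We may assume it is not eventually periodic. We first write $z=T\mu(z')$ with $T\in\{0,1\}^{(4)}$, distinguishing three cases.

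*Case L: $z$ does not contain 011.* Then $z=1^m\tilde z$, where $\tilde z$ begins with 0 and has no factor 11. Let $r\ge1$ be the least number of zeros between successive ones of $\tilde z$. Then $\tilde z=\mu_L^r(z')$, where $z'$ begins with 0 and contains 11. So $z'$ contains 011.

*Case R: $z$ contains 011 but not 100.* Symmetrically, $z=0^m\mu_R^r(z')$, where $r\geq1$ and $z'$ contains 100.

*Case M: $z$ contains both 011 and 100.* We claim that $z$ has no factor $10(01)^k00$ with $k\ge0$. Suppose it has one. Put $W=0(01)^{k+1}$ and $W'=0(01)^{k+2}$, and consider $Y(WW',W'W)$.

Its words beginning with 0 are smaller than any word $011\cdots$. Its words beginning with 1 begin with $101$ or $10(01)^{k+1}$, so they are larger than any word $10(01)^k00\cdots$. It is therefore a horseshoe for $z$, a contradiction. Symmetrically, $z$ has no factor $01(10)^k11$.

Let $T$ be the prefix of $z$ before the first occurrence of 011 or 100. It is a power of a letter followed by an alternating word, so $T\in\{0,1\}^{(4)}$.

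Cut the rest of $z$ into pairs of letters, and suppose the first constant pair is 00. If some earlier pair is 10, we obtain a factor $10(01)^k00$. If all earlier pairs are 01, then $T$ is followed by 010, contrary to its definition. The pair 11 is excluded symmetrically. Hence $z=T\mu_M(z')$.

In every case $z'$ is not eventually periodic, and by Lemma 8 it has no horseshoe. So we can iterate. Case L never follows Case L, and Case R never follows Case R.

After $i$ steps, $z$ is a finite word $Z_i$ followed by an infinite word over a pair $(s_i,t_i)$, in which both $s_i$ and $t_i$ are used. We start from $(0,1)$, and each step replaces $(s,t)$ by
$$(s,ts^r),\qquad(st^r,t)\qquad\text{or}\qquad(st,ts).$$
The pairs produced by the third move are the Farey descendants of [Cl].

The quantity $\min(|s_i|,|t_i|)$ at least doubles in any two consecutive steps. Put $D_i=\{Z_i,s_i,t_i\}$ and $N_i=|Z_i|+|s_i|+|t_i|\ge2^{\lfloor i/2\rfloor}$. Then $D_{i+1}\subset D_i^{(5)}$. Moreover $z$ has a prefix $Z_is_i^mt_i$ or $Z_it_i^ms_i$ with $m\ge1$. This prefix lies in $D_i^{(5)}$ and has length at least $N_i$. Lemma 7 applies with $\gamma=4/3$. ∎

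**Proof of Theorem 2(c).** A horseshoe for an element of $X(u,u')$ is contained in $X(u,u')$. If the entropy is zero there is no such horseshoe, and Proposition 9 applies. ∎

## 4. Comparing places

Normalize the absolute values of $K$ so that the product formula holds and $h(x)=\sum_w\log^+|x|_w$ is the absolute logarithmic height. They satisfy the triangle inequality. We use $h(x+y)\le h(x)+h(y)+\log2$, and Liouville's inequality $\bigl|\log|x|_w\bigr|\le h(x)$ for $x\ne0$. Let $H$ denote the multiplicative projective height.

**Subspace Theorem** (Schmidt, Schlickewei; see [BG, §7.2]). *Let $S$ be a finite set of places containing the archimedean ones, and let $N\ge2$ and $\varepsilon>0$. For each $u\in S$, let $\ell_{u,1},\dots,\ell_{u,N}$ be linearly independent linear forms in $N$ variables over $K$. Then the nonzero $X\in\mathcal O_S^N$ with*
$$\prod_{u\in S}\prod_{i=1}^N|\ell_{u,i}(X)|_u<H(X)^{-\varepsilon}$$
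*lie in finitely many proper subspaces of $K^N$.*

Put $\alpha=1/\beta$. Fix such a set $S$ for which $\alpha$ is an $S$-unit, and let
$$S_0=\{w:|\alpha|_w<1\}\subset S .$$
Note that $v\in S_0$. Fix positive integers $L_j\to\infty$.

To avoid repeated extraction of subsequences, fix a nonprincipal ultrafilter on the indices $j$. In this section and the next, "almost all $j$" and limits in $j$ refer to this ultrafilter. Sequences that agree for almost all $j$ are identified.

**The field $F$.** The classes of sequences $y=(y_j)$ in $K$ with $h(y_j)=O(L_j)$ form a field $F\supset K$. For $y\in F^\times$ and $w\in S_0$, put
$$\hat h(y)=\lim_j\frac{h(y_j)}{L_j},\qquad \nu_w(y)=\lim_j\frac{\log|y_j|_w}{L_j\log|\alpha|_w}.$$
Both limits are finite. Set $\nu_w(0)=\infty$. Since $L_j\to\infty$, we have
$$\nu_w(yy')=\nu_w(y)+\nu_w(y'),\qquad\nu_w(y+y')\ge\min(\nu_w(y),\nu_w(y')),$$
even when $w$ is archimedean. Also $\nu_w$ vanishes on $K^\times$.

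**The subfield $E$.** Let $\Gamma$ be the totally ordered group of classes of integer sequences $t=(t_j)$ with $t_j=O(L_j)$. It contains $\mathbb Z$ as the constant sequences, and $\Gamma/\mathbb Z$ is torsion-free. For $t\in\Gamma$, put $\alpha^t=(\alpha^{t_j})\in F$. Let $R$ be the ring spanned over $K$ by these elements, and let $E\subset F$ be its field of fractions.

Consider a sum $r=\sum_{k=1}^n\lambda_k\alpha^{t^{(k)}}$ with $n\geq1$, $\lambda_k\in K^\times$, and exponents $t^{(1)}<\dots<t^{(n)}$ that are pairwise incongruent modulo $\mathbb Z$. Every nonzero element of $R$ has this form. For $k>1$ we have $t^{(k)}_j-t^{(1)}_j\to+\infty$. Hence $r_j\alpha^{-t_j^{(1)}}\to\lambda_1$ at every $w\in S_0$. Two facts follow.

1. Powers $\alpha^t$ with exponents pairwise incongruent modulo $\mathbb Z$ are linearly independent over $K$.
2. We have $\nu_w(r)=\lim_j t_j^{(1)}/L_j$ for every $w\in S_0$. So all the $\nu_w$ restrict to the same valuation $\nu$ on $E$.

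**Proposition 10.** *Let $B_1,\dots,B_e\in F$ be linearly independent over $E$ and represented by sequences of $S$-integers. There is a constant $c$ such that*
$$\Bigl|\,\nu_w\Bigl(\sum_ir_iB_i\Bigr)-\min_i\nu(r_i)\Bigr|\le c$$
*for all $w\in S_0$ and all nonzero $(r_1,\dots,r_e)\in E^e$.*

The essential point is that $c$ does not depend on the number of monomials in the $r_i$.

*Proof.* Put $\Lambda=\sum r_iB_i\neq0$. Clearly $\nu_w(\Lambda)\ge\min\nu(r_i)+\min\nu_w(B_i)$. We prove an upper bound. The difference to be bounded is unchanged when all $r_i$ are multiplied by one element of $E^\times$, so we may assume that $r_i\in R$.

*Normalization.* The exponents occurring in the $r_i$ generate a finitely generated subgroup of $\Gamma/\mathbb Z$, which is free. Lifting a basis gives a finitely generated free abelian group $G\subset\Gamma$ with $G\cap\mathbb Z=\{0\}$. Absorbing constant powers of $\alpha$ into the coefficients, write
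$$r_i=\sum_{t\in\Delta}\lambda_{i,t}\alpha^t,\qquad\lambda_{i,t}\in K.$$
Here $\Delta\subset G$ is finite, and each $t\in\Delta$ has a nonzero coefficient for some $i$.

After dividing by $\alpha^{\min\Delta}$ and renumbering the $B_i$, we have $\min\Delta=0$ and $\lambda_{1,0}\ne0$. Then $\min_i\nu(r_i)=0$.

*The points.* Choose a finite nonempty $\Phi\subset G$ such that $\Psi=\Phi+\Delta$ satisfies $|\Psi|\le2|\Phi|$. A sufficiently large box in $G$ will do. Note that $\Phi\subset\Psi$.

Put $N=e|\Psi|$. If $N=1$, then $\Lambda\in K^\times B_1$ and (2) below is immediate. Assume $N\ge2$, and consider
$$X=(B_i\alpha^\psi)_{1\le i\le e,\ \psi\in\Psi}\in F^N .$$
It is represented by points $X_j\in\mathcal O_S^N$ with $\log H(X_j)=O(L_j)$. By fact 1 and the hypothesis on the $B_i$, its coordinates are linearly independent over $K$.

*The linear forms.* At each place of $S$ other than $w$, take the coordinate forms $\mathsf X_{i,\psi}$. At $w$, take the same forms, except that for each $\phi\in\Phi$ we replace $\mathsf X_{1,\phi}$ by
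$$\ell_\phi=\sum_{i=1}^e\sum_{t\in\Delta}\lambda_{i,t}\,\mathsf X_{i,\phi+t}.$$
The coefficients of the variables $\mathsf X_{1,\phi'}$, $\phi'\in\Phi$, in the forms $\ell_\phi$ make a triangular matrix with respect to the order of $G$. Its diagonal entries are $\lambda_{1,0}\ne0$. So the forms at $w$ are linearly independent. They do not depend on $j$, and $\ell_\phi(X)=\alpha^\phi\Lambda$.

*The estimate.* Powers of $\alpha$ contribute 1 to a product over $S$. For almost all $j$, the double product in the Subspace Theorem is therefore
$$\Pi_j=\Bigl(\prod_{i=1}^e\prod_{u\in S}|B_{i,j}|_u\Bigr)^{|\Psi|}\Bigl(\frac{|\Lambda_j|_w}{|B_{1,j}|_w}\Bigr)^{|\Phi|}.$$
Put $b=\sum_i\hat h(B_i)$ and $\kappa_w=-\log|\alpha|_w>0$. Then
$$\lim_j\frac{\log\Pi_j}{L_j}\le|\Phi|\Bigl(2b-\kappa_w\bigl(\nu_w(\Lambda)-\nu_w(B_1)\bigr)\Bigr).$$

Suppose the right side is negative. Since $\log H(X_j)=O(L_j)$, there is an $\varepsilon>0$ with $\Pi_j<H(X_j)^{-\varepsilon}$ for almost all $j$. By the Subspace Theorem and the ultrafilter property, a single proper subspace of $K^N$ contains almost all $X_j$. This contradicts the linear independence of the coordinates of $X$. Hence

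$$\nu_w(\Lambda)\le\max_i\nu_w(B_i)+2b/\kappa_w.\tag{2}$$

This bound does not depend on the $r_i$, and $S_0$ is finite. ∎

## 5. Proof of Theorem 1

For a finite word $W=w_0\cdots w_{n-1}$, put $[W]=\sum w_i\alpha^i$. For $m\le n$ we have

$$x_m=\bigl[\mathbf a[m,n)\bigr]+\alpha^{n-m}x_n.\tag{3}$$

If there are finitely many tails, then $x_m=x_n$ for some $m<n$. By (3), $x_m$ and then $x_0$ lie in $\mathbb Q(\beta,\mathcal A)$.

Conversely, suppose $x_0$ is algebraic. Replace $K$ by $K(x_0)\subset K_v$, with the induced place. Choose $S$ as in Section 4 so that also $\mathcal A\cup\{x_0\}\subset\mathcal O_S$. Then all $x_n$ lie in $\mathcal O_S$.

**Step 1: the series $\sum a_n\alpha^n$ has sum $x_0$ in $K_w$ for every $w\in S_0$.**

Take $L_j$ and $D_j=\{W_{1,j},\dots,W_{d,j}\}$ from the definition of renormalizability, repeating words if necessary. Since $h([W])=O(|W|+1)$, each sequence $([W_{i,j}])_j$ defines an element of $F$. Let $\mathcal V$ be the $E$-span of these $d$ elements and the constant $x_0$.

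We claim that if $k$ is fixed, $W_j\in D_j^{(k)}$ for almost all $j$, and $|W_j|=O(L_j)$, then $([W_j])_j\in\mathcal V$.

If almost all $W_j$ are empty, this is clear. Otherwise, for $k=0$ there is an $i$ with $W_j=W_{i,j}$ for almost all $j$. For $k>0$, either $W_j=U_jV_j$ for almost all $j$, or $W_j=U_j^{e_j}$ for almost all $j$ with $U_j$ nonempty and $e_j\ge1$. The constituent words lie in $D_j^{(k-1)}$ and are no longer than $W_j$. The claim follows by induction from
$$[UV]=[U]+\alpha^{|U|}[V],\qquad[U^e]=\frac{1-\alpha^{e|U|}}{1-\alpha^{|U|}}\,[U],$$
because the coefficients define elements of $E$.

Choose a basis of $\mathcal V$ among its generators. Proposition 10 gives a constant $c$ such that

$$\nu_w(y)\ge\nu_v(y)-2c\qquad(y\in\mathcal V,\ w\in S_0).\tag{4}$$

Fix an integer $M>2c$. By renormalizability and Lemma 6, there are a fixed $k$ and, for all large $j$, prefixes $Z_j\in D_j^{(k)}$ of $\mathbf a$ with $ML_j\le|Z_j|\le(M+1)L_j$. By the claim, $y=(x_0-[Z_j])_j$ lies in $\mathcal V$.

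The tails are bounded at $v$, so (3) gives $\nu_v(y)\ge M$. By (4), $\nu_w(y)>0$ for every $w\in S_0$. Hence $[Z_j]\to x_0$ in $K_w$. The $[Z_j]$ are partial sums, of lengths tending to infinity, of a series that converges in $K_w$. This proves Step 1.

It follows that $x_n=\sum_ia_{n+i}\alpha^i$ in $K_w$. Thus $(x_n)$ is bounded at every $w\in S_0$.

**Step 2: there are finitely many tails.**

Suppose not. List the distinct values of $(x_n)$ as $y_1,y_2,\ldots$ in order of first appearance, with $y_k=x_{n_k}$. Since $x_{n+1}=\beta(x_n-a_n)$, each $y_k$ with $k\ge2$ equals $\beta(y_i-a)$ for some $i<k$ and $a\in\mathcal A$.

At a place $w\in S\setminus S_0$ we have $|\beta|_w\le1$, so induction gives $|y_k|_w=O(k)$. At the places of $S_0$ the $y_k$ are bounded, and outside $S$ they are integral. Therefore $h(y_k)=O(\log(2k))$.

Let $m\ge1$. Two of the positions $n_1,\dots,n_{P(m)+1}$ carry the same factor of length $m$. The corresponding tails satisfy
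$$0<|y_k-y_l|_v=O(|\alpha|_v^m).$$
Liouville's inequality now gives $m=O(\log(2P(m)))$, with a constant independent of $m$. This contradicts zero entropy. ∎

## 6. Applications

We use the following observation. A sequence that is bounded at $v$ and satisfies $x_n=a_n+x_{n+1}/\beta$ is the sequence of tails of $\mathbf a$ at $v$.

**Proof of Corollary 3(a).** Let $T_\beta x=\beta x\bmod1$. The digits of $x$ are $a_n=\lfloor\beta T_\beta^nx\rfloor$, and the tails are $x_n=\beta T_\beta^nx$. If $x$ is algebraic and $\mathbf a\in\mathcal R$, then the orbit of $x$ is finite by Theorem 1. So $\mathbf a$ is eventually periodic. The last assertion follows from Theorem 2(a). ∎

**Proof of Corollary 3(b).** A *return word* to a factor $u$ is a word $\mathbf a[i,i')$, where $i<i'$ are consecutive positions at which $u$ starts. We use two properties of uniformly recurrent dendric words, called tree sets in [B+]:

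- $P(n)=(|\mathcal A|-1)n+1$;
- the return words to any nonempty factor generate the free group on $\mathcal A$.

The second property is also the one used in [SS]. By the first, $\mathbf a\in\mathcal R$.

Suppose the sum is algebraic. By Theorem 1, distinct tails are separated by a fixed positive distance. So, for some $m\geq1$, the tail $x_n$ depends only on $\mathbf a[n,n+m)$. Fix a factor $u$ of length $m$, and let $x^*$ be the corresponding tail.

Let the free group on $\mathcal A$ act on $\mathbb C$, with the letter $a$ acting by $x\mapsto a+\alpha x$. By (3), every return word to $u$ fixes $x^*$. Hence every letter fixes $x^*$. Thus $a=(1-\alpha)x^*$ for all $a\in\mathcal A$, contradicting $|\mathcal A|\ge2$. ∎

**Proof of Corollary 4.** The $a_n$ are bounded integers because $\sum c_i\beta^i=0$. Write
$$\sum c_iX^i=(X-\beta)g(X),\qquad g(X)=\sum b_iX^i,$$
and put $x_n=-\beta\sum_ib_im_{n+i}\in\mathbb Q(\beta)$. Then $x_n=a_n+x_{n+1}/\beta$. In $\mathbb R$ we have $x_n=-\xi g(\beta)\beta^{n+1}+O(1)$ with $g(\beta)\ne0$. So $(x_n)$ takes infinitely many values.

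By the hypothesis on $\beta$, the field $\mathbb Q(\beta)$ has a place $v$ with $|\beta|_v>1$ other than the given real place. If $v$ is non-archimedean, then $(x_n)$ is bounded at $v$ because the $m_n$ are integers. Otherwise $v$ comes from an embedding $\iota$ with $\iota\beta\ne\beta$. Then $(\iota g)(\beta)=0$, so $\iota x_n=O(1)$.

In both cases the $x_n$ are the tails of $\mathbf a$ at $v$. They are algebraic and infinite in number, so $\mathbf a\notin\mathcal R$ by Theorem 1. ∎

If $m_0\ge1$ and $m_{n+1}=\lceil pm_n/q\rceil$, then $m_n(q/p)^n$ is nondecreasing with increments $O((q/p)^n)$. So $m_n=\xi(p/q)^n+O(1)$ with $\xi>0$, and Corollary 4 applies. For $p/q=3/2$, the digit $2m_{n+1}-3m_n$ is the parity of $m_n$.

**Proof of Theorem 5.** Suppose $\xi(p/q)^n=m_n+\theta_n$ with $\xi\neq0$, $m_n\in\mathbb Z$ and $\theta_n\in I$. Then
$$a_n=qm_{n+1}-pm_n=p\theta_n-q\theta_{n+1}.$$
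In both cases $pI-qI$ contains at most two integers. So $a_n=k+z_n$ for an integer $k$ and a binary word $z$. By Corollary 4, $z\notin\mathcal R$. We show that $z\in\mathcal R$.

Put $\rho=q/p$, and write $[y]=\sum y_i\rho^i$ for a binary word $y$. Let $\sigma$ be the shift. The only bounded solution of $p\theta_n-q\theta_{n+1}=k+y_n$ is
$$\theta_n=\frac{k}{p-q}+\frac{[\sigma^ny]}p.$$
Hence $(k+y_n)\in\Omega(I)$ if and only if all $[\sigma^ny]$ lie in $J=pI-pk/(p-q)$. Write $J=[J_0,J_1]$.

(a) Here $|J|=1$. Suppose $z$ has suffixes $1W1z'$ and $0W0z''$. Since $[z'],[z'']\in J$,
$$[1W1z']-[0W0z'']\ge1+\rho^{|W|+1}(1-\rho)>1,$$
which is impossible. A binary word with no pair of factors $0W0$, $1W1$ is balanced and satisfies $P(n)\le n+1$ [Lo, §2.1.1]. So $z\in\mathcal R$ by Theorem 2(a).

(b) Put $\eta_0=\rho J_1$ and $\eta_1=1+\rho J_0$. Then $\eta_1-\eta_0=1-q|I|>0$. Suffixes of $z$ beginning with 0 have value at most $\eta_0$, and those beginning with 1 have value at least $\eta_1$. Thus $z$ avoids the hole $(\eta_0,\eta_1)$.

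Suppose $z$ has a horseshoe $Y$. We show that $Y$ avoids the same hole. Let $\delta\ge0$ be the least number such that all $y\in Y$ satisfy
$$[y]\le\eta_0+\delta\ \text{ if }y_0=0,\qquad[y]\ge\eta_1-\delta\ \text{ if }y_0=1.$$
Let $y=0\cdots\in Y$, and take a suffix $z'=0\cdots$ of $z$ with $y\preceq z'$. If they first differ at position $n\ge1$, then
$$[y]-[z']\le\rho^n(\eta_0+\delta-\eta_1)\le\rho\delta.$$
So $[y]\le\eta_0+\rho\delta$, and this also holds if $y=z'$. Symmetrically, $[y]\ge\eta_1-\rho\delta$ when $y_0=1$. Therefore $\delta\le\rho\delta$, and $\delta=0$.

Now let $y\in Y$, and take $m,m'$ from (1). Then $[01^my]\le\rho J_1$ and $[10^{m'}y]\ge1+\rho J_0$. Since $0\le[y]\le1/(1-\rho)$, we get
$$J_0\le[0^{m'}y]\le[y]\le[1^my]\le J_1.$$
So $\Omega(I)$ contains a copy of $Y$, contradicting zero entropy.

Hence $z$ has no horseshoe, and it is renormalizable by Proposition 9. It has zero entropy because $(k+z_n)\in\Omega(I)$. Thus $z\in\mathcal R$. ∎
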